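\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Large genus growth]{The large genus growth of the Gromov-Witten potential of a Calabi-Yau category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\newtheorem{ntheorem}{Theorem}
\newtheorem*{utheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\begin{abstract}
Costello attached an all genus potential to a Calabi-Yau $A_\infty$ category with a splitting of its Hodge filtration. We show that the genus $g$ term of this formal series converges on a ball which is independent of $g$, and is bounded there by $C^{g+1}(2g)!$. We assume growth conditions on the higher products and on the splitting, which hold for the derived category of every smooth projective Calabi-Yau. So the B model of a compact Calabi-Yau obeys the bound that Shenker predicted for closed string theories, and its Borel transform converges.

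The proof constructs a new solution of the quantum master equation. It is made from ribbon graphs whose faces are capped off, and its coefficients grow only exponentially.
\end{abstract}

\maketitle

\section{Notation}

The ground field is $\C$. The variable $u$ has degree $-2$. Commutators are graded, and the Koszul sign rule is understood. The letter $C$ denotes a constant which may change from line to line. In Theorem \ref{thm vertices} and sections \ref{sec circles} to \ref{sec comparison} it is absolute. Elsewhere it may depend on the algebra and the splitting, but on nothing else.

\section{Acknowledgements}

Several ideas used below come from other people. The comparison of solutions of the master equation by a uniqueness theorem is Costello's \cite{C2}. The restoration of the missing disc in a positive boundary field theory is studied by Deshmukh \cite{De}. The graph differential which is allowed to contract every edge is the noncommutative Batalin-Vilkovisky operator of Barannikov and Hamilton \cite{Ba,Ha}; see also \cite{MW}. Averaging over the sides of a face goes back to Kontsevich and Igusa \cite{Ko,Ig}. The cancellation in Lemma \ref{lem circle} is a version of the known fact that powers of the orientation cocycle of the circle have small norm. Our recursion was suggested by the dilaton equation, which Shen and Tu \cite{ST} proved for these invariants, although we do not use their theorem.

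\section{The potential of a Calabi-Yau algebra}\label{sec potential}

Let $A$ be a smooth, finite dimensional, unital, cyclic $A_\infty$ algebra, graded by $\Z$ or $\Z/2$. We assume that its Hodge to de Rham spectral sequence degenerates, which is automatic in the $\Z$ graded case \cite{Ka}. Let $L$ be the normalised Hochschild complex, shifted by the Calabi-Yau dimension. It is spanned by words $a_0|a_1|\cdots|a_\ell$, and we call $\ell$ the length. Put
$$
H=H_*(L),\qquad L_+=L[[u]],\qquad L_-=L((u))/uL[[u]],\qquad Q=b+uB .
$$
The Mukai pairing $\ip{\ ,\ }$ on $L$ is non-degenerate on $H$ \cite{Shk}. A \emph{splitting} is a $\C[[u]]$ linear isomorphism $s:H[[u]]\to H_*(L_+)$ which is the identity modulo $u$ and preserves the sesquilinear extension of this pairing.

We recall Costello's potential \cite{C2}, in the form given by C\u ald\u araru, Costello and Tu \cite{CCT,CT}.

\subsection{The field theory}

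The topological conformal field theory on $L$ is described by \emph{black and white graphs} \cite{C1,KS,WW}. These are ribbon graphs with white vertices, and with black vertices of valence at least three. The faces are the inputs, and each contains one leaf. The white vertices are the outputs. Each of them has a \emph{start}, which is either one of its half-edges or an extra leaf labelled by the unit. The differential expands vertices. Connected graphs of genus $g$, with $k\ge1$ inputs and $l$ outputs, compute the homology of the moduli space of curves with $k+l$ framed points.

To compose an output with an input, we join the start to the leaf, and distribute the other half-edges over the corners of the face, keeping their cyclic order. A unit leaf which is not a start is erased if its vertex is black and trivalent. Otherwise it makes the graph zero. A graph acts on $L$ in a similar way. The letters of each input are distributed over a face, with $a_0$ at the leaf. The black vertices are evaluated using the products $m_k$ and the edges using the inverse pairing. The outputs are read off at the white vertices.

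We need three particular operations.
\begin{enumerate}
\item At an output, $B$ replaces a start at a half-edge by the sum of the unit starts in all corners. At an input, it moves a leaf from a trivalent black vertex to all corners of its face. In the other cases it is zero.
\item The Mukai pairing is given by the \emph{Mukai graph}. This is a circle with two trivalent vertices, whose leaves point into opposite faces.
\item The disc with one input gives the functional $\tr$. It pairs a word of length zero with the unit, and kills longer words. Composition with it turns a univalent white vertex into a unit leaf, and is zero on other white vertices.
\end{enumerate}

\subsection{String vertices}

Let $\Delta$ be the second order operator on $\Sym L_-$ given by $\ip{By,y'}$ on the coefficients of $u^0$. With the differential $Q+\hbar\Delta$ and the bracket induced by $\Delta$, the space $\h=\Sym^{\ge1}(L_-)[[\hbar,\lambda]]$ is an odd dg Lie algebra.

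Let $\widehat\g$ be the completed span of the connected black and white graphs with $2g-2+k+l>0$, carrying a power $u^{-j}$, $j\ge0$, at each input and output. They are antisymmetric in the inputs, symmetric in the outputs, and weighted by $\hbar^g\lambda^{2g-2+k+l}$. This is a dg Lie algebra. Its differential is $\partial+\sum uB+\iota+\hbar\Delta$, where $\iota$ turns an output into an input by means of the Mukai graph. Its bracket sews outputs to inputs through $B$. The same formulas define a dg Lie algebra $\widehat\h$ of multilinear maps from $L_+$ to $\Sym L_-$. The field theory gives a map $\rho:\widehat\g\to\widehat\h$.

\begin{utheorem}[\cite{CCT,CT}]
Up to gauge equivalence, $\widehat\g$ contains a unique Maurer-Cartan element $\widehat V$ such that $\widehat V_{g,k,l}$ is a chain of degree $6g-7+3k+2l$ and $\widehat V_{0,1,2}$ represents half the class of a point. The map $\iota:\h\to\widehat\h$ is a quasi-isomorphism of dg Lie algebras.
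\end{utheorem}

Let $\beta^A\in\h$ be any Maurer-Cartan element such that $\iota\beta^A$ is gauge equivalent to $\rho(\widehat V)$. Then $\exp(\beta^A/\hbar)$ defines a state in the homology of the Fock space. A splitting polarises $H_*(L((u)))$, and turns this state into a function
$$
\exp\sum \hbar^{g-1}\lambda^{2g-2+n}F_{g,n}(t),\qquad F_{g,n}(t)=\frac1{n!}\ip{t,\ldots,t}_g ,
$$
of $t=\sum t_ku^k\in H[[u]]$. Here $n\ge1$ and $2g-2+n>0$. We write $\tau_k(\gamma)$ for the insertion $\gamma u^k$.

\subsection{The main theorem}

Choose a basis of $A$ containing the unit, and a basis of $H$. This gives a basis of words for $L$. We use the $\ell^1$ norms for these bases. Elements of $H$ and $\C$ have length zero.

\begin{definition}
The algebra $A$ is \emph{convergent} if $\|m_k\|\le C^k$.

Let $T=\sum_{j\ge0}T_ju^j$ be a series of linear maps, whose source and target are among $L$, $H$ and $\C$. It is \emph{Gevrey} if $T_j$ takes each basis element of length $\ell$ to an element of length at most $C(\ell+j+1)$ and norm at most $C^{\ell+j+1}j!$. A splitting is Gevrey if it is induced by a Gevrey chain map $H[[u]]\to L_+$.
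\end{definition}

We will see that a convergent algebra always has Gevrey splittings, and that in the $\Z$ graded case all graded splittings are Gevrey.

\begin{ntheorem}\label{thm main}
If $A$ is convergent and $s$ is Gevrey, then
$$
\bigl|\ip{\tau_{k_1}(\gamma_1),\ldots,\tau_{k_n}(\gamma_n)}_g\bigr|\ \le\ C^{2g-2+n}\,\frac{(2g)!\;n!}{k_1!\cdots k_n!}\,\prod_i\|\gamma_i\|
$$
for all $g$, $n$, $k_i$ and $\gamma_i$. The series $F_g=\sum_nF_{g,n}$ all converge on one ball for the norm $\|t\|=\sup_k\|t_k\|/k!$, and on this ball $|F_g|\le C^{g+1}(2g)!$. In particular the Borel transform $\sum_gF_g(t)\zeta^{2g}/(2g)!$ is holomorphic near $(t,\zeta)=(0,0)$.
\end{ntheorem}

\begin{remarks}
\begin{enumerate}
\item The hypotheses hold for the derived category of any smooth projective Calabi-Yau. This is Theorem \ref{thm B} in section \ref{sec B}.
\item The factorials cannot be improved. The invariants of $A=\C$ are those of a point \cite{Tu}. For these, $\ip{\tau_{3g-2}}_g=1/(24^gg!)$, and $\ip{\tau_{k_1}\cdots\tau_{k_n}}_0=(n-3)!/\prod k_i!$ when $\sum k_i=n-3$.
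\item We do not prove a lower bound for any particular Calabi-Yau threefold. Nor do we continue the Borel transform beyond its disc of convergence.
\end{enumerate}
\end{remarks}

\section{Informal outline of the proof}

The element $\widehat V$ is found by obstruction theory, which gives no control of its size. Further choices are needed to invert $\iota$. We avoid both steps by writing down a universal solution of the master equation which has no inputs.

\subsection{Capping the faces}\label{sec caps}

As the Mukai pairing is non-degenerate, there are a cycle $\omega\in L_+$ and a functional $\eta$ on $L_-$ with
\begin{equation}\label{eq cap}
\eta\circ Q=\ip{\omega,-}-\tr .
\end{equation}
Feeding $\omega$ into a face amounts to gluing in a disc. The functional $\eta$ provides a homotopy which removes the disc again.

Define $\widehat\g^c$ like $\widehat\g$, but allow any number of additional faces, called \emph{capped}, and of additional white vertices, called \emph{$\eta$-vertices}. These are unlabelled and carry powers of $u^{-1}$. They are not counted in $k$ and $l$, and are not used by $\iota$, $\Delta$ or the bracket. Each $\eta$-vertex adds one to the degree. The differential has an extra term $d_\eta$, which composes an $\eta$-vertex with the Mukai graph minus the disc, and caps the new face.

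Let $\g^c$ be the similar space of graphs with $k=0$ and $l\ge1$. It is a dg Lie algebra in the same way as $\h$. Evaluation on $\omega$ and $\eta$ gives maps of dg Lie algebras $\rho:\g^c\to\h$ and $\rho:\widehat\g^c\to\widehat\h$. They commute with $\iota$.

\begin{ntheorem}\label{thm vertices}
There is a Maurer-Cartan element $\beta\in\g^c$ such that $\iota\beta$ is gauge equivalent to $\widehat V$ in $\widehat\g^c$, and with the following property. Let $\chi=2g-2+n$, and write $\beta_{g,n}=\sum c_\Gamma\Gamma$, where the graph $\Gamma$ carries the powers $u^{-j_1},u^{-j_2},\ldots$. Then each $\Gamma$ has at most $C\chi$ edges, $\sum j_i\le C\chi$, and
$$
\sum_\Gamma|c_\Gamma|\prod_ij_i!\ \le\ C^{\chi}(2g)! .
$$
\end{ntheorem}

The factors $j_i!$ are needed because the coefficient of $u^j$ in a negative cyclic cycle typically has size $j!$.

\subsection{The construction of $\beta$}

The differential $D$ in the master equation contracts edges which have a black end. If we also contract the edges with two white ends, we get a larger differential $D+\alpha$. We will find an operator $a$, which adds one capped face or one $\eta$-vertex, such that $[D+\alpha,a]=\alpha$. The path ordered exponential of $a$ intertwines $D+\alpha$ with $D$. Applied to the empty graph it gives $\exp\beta$.

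A graph with $m$ caps and $\eta$-vertices can be built up in about $m!$ ways, and the path ordering gives each way a weight of at most $1/m!$. Therefore the coefficient of a graph is only exponentially large. The factor $(2g)!$ comes from the number of graphs.

\subsection{Relations with earlier work}

Shenker \cite{Sh} argued that closed string perturbation series grow like $(2g)!$. For the topological string \cite{BCOV} on a compact Calabi-Yau threefold, this is the starting point of the study of Borel singularities, and it is supported by numerical work \cite{GKKM}.

The theorems we know of concern semisimple theories. Coates and Iritani \cite{CI} deduced convergence in every genus from Givental's formula. Borot, Eynard and Giacchetto \cite{BEG} proved the factorial bound for topological recursion on regular spectral curves. These methods do not apply to a compact Calabi-Yau, which is not semisimple.

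For the categorical invariants, recent work gives the holomorphic anomaly equations \cite{ST} and the behaviour at a conifold \cite{Lim}. The anomaly equations determine $F_g$ only up to a holomorphic function, which is new in each genus. Theorem \ref{thm main} bounds the whole of $F_g$.

\section{Circles}\label{sec circles}

By a \emph{circle} we mean an oriented circle $X$ with a cell decomposition. On its cellular chains $C(X)$, let $B$ send each $0$-cell to the fundamental cycle $[X]$. Put
$$
T(X)=C(X)[u,u^{-1}],\qquad C_-(X)=T(X)/uC(X)[u],
$$
with differential $d=\partial+uB$. A subdivision induces maps of these complexes, and so does a collapse of some of the $1$-cells. The dual of $T(X)$ is the same complex for the dual cell decomposition, and duality exchanges subdivisions with collapses.

For a $0$-cell $w$, define a $u$ linear operator $\kappa_w$ on $T(X)$. It sends a $0$-cell $v$ to the positive arc from $w$ to $v$, which is zero if $v=w$. It sends the $1$-cell ending at $w$ to $u^{-1}w$, and the other $1$-cells to zero. One checks on cells that $[d,\kappa_w]=1$, and that $\kappa_w$ commutes with subdivision. Let
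$$
\kappa(w_0,\ldots,w_n)=\frac1{(n+1)!}\sum_{\tau}\operatorname{sgn}(\tau)\,\kappa_{w_{\tau(0)}}\cdots\kappa_{w_{\tau(n)}},
$$
extended multilinearly to $0$-chains. Then
\begin{equation}\label{eq koszul}
[d,\kappa(w_0,\ldots,w_n)]=\sum_i(-1)^i\kappa(w_0,\ldots,\widehat{w_i},\ldots,w_n).
\end{equation}

\begin{lemma}\label{lem circle}
For $0$-cells $w_i$, the coefficient of $u^{-j}$ in any matrix entry of $\kappa(w_0,\ldots,w_n)$ has absolute value at most $6^{n+1}/j!$.
\end{lemma}

\begin{proof}
For $0$-cells $v,y,z$ we have $\kappa_y\kappa_zv=u^{-1}y$ if $z$ lies in the open arc from $v$ to $y$, and $\kappa_y\kappa_zv=0$ otherwise. When $v=y$ this arc is the complement of $v$.

Apply a product of $n+1$ operators $\kappa_w$ to a cell. Apart from at most one factor at each end, the product consists of $q$ pairs $\kappa_{y_i}\kappa_{z_i}$ acting on $0$-cells. The result is a multiple of $u^{-q}$ or $u^{-q-1}$. Fix all the factors other than the $\kappa_{z_i}$, which can be done in $(n+1)!/q!$ ways. The alternating sum over the $z_i$ is a $q\times q$ determinant, each row of which is the indicator function of an arc.

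Subtract from each column the next one. Each row then has at most three non-zero entries, all $\pm1$, so the determinant is at most $3^q$. The matrix entry is therefore at most $3^q/q!\le6^{n+1}/j!$.
\end{proof}

\section{The complex of capped graphs}

\subsection{Graphs and their contractions}

In this section and the next, a \emph{graph} is a ribbon graph with no leaves or starts. It may be empty or disconnected, but each component has a white vertex. A vertex is black and at least trivalent, or white, or an $\eta$-vertex, or a univalent \emph{unit} vertex. No vertex is isolated. All faces are thought of as capped. Put
$$
\chi(\Gamma)=\#\{\text{edges}\}-\#\{\text{non-white vertices}\}-\#\{\text{faces}\}.
$$
This is $2g-2+n$ for a connected graph of genus $g$ with $n$ white vertices.

A face determines a circle, whose $0$-cells are its sides and whose $1$-cells are its corners. A vertex determines a circle, whose $0$-cells are its half-edges and whose $1$-cells are its corners. A \emph{framing} of the face or vertex is an element of $C_-$ of this circle.

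A set $F$ of edges is \emph{admissible} if the following hold.
\begin{enumerate}
\item $F$ does not contain all the edges of any face, and meets no unit vertex.
\item Each component of $F$ containing an $\eta$-vertex is a tree whose other vertices are black.
\end{enumerate}
To form $\Gamma/F$, we replace each component of $F$ by one vertex for each of its boundary cycles. A tree of black vertices gives a black vertex, and a tree as in (2) gives an $\eta$-vertex. All other new vertices are white. A set is admissible if and only if its edges can be contracted one at a time, in some order or equivalently in every order. Framings on $\Gamma/F$ are carried to $\Gamma$, by subdivision at faces and by collapse at vertices.

An \emph{orientation} is an ordering of the edges, faces and $\eta$-vertices, up to even permutations. An element $w$ of $\G$ assigns to each oriented graph an element $w(\Gamma)$ of the tensor product of the spaces of framings of its faces and $\eta$-vertices. It is invariant under isomorphisms and odd in the orientation. We think of it as the chain $\sum w(\Gamma)\,\Gamma/|\Aut\Gamma|$. The differential is
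$$
(\delta w)(\Gamma)=d\,w(\Gamma)+\sum_{e\text{ admissible}}w(\Gamma/e),
$$
where $e$ comes first in the orientation. By the remarks above, $\delta^2=0$.

Write $\delta=D+\alpha$, where $\alpha$ is the sum over the edges with both ends white, including loops. Then $D$ preserves $\chi$, and $\alpha$ raises it by one. The empty graph gives a cycle $1\in\G$.

\subsection{A distinguished vertex or face}

Let $\G^v$ be the similar complex of graphs with a distinguished $\eta$-vertex. Let $\G^f$ be the complex of graphs with a distinguished face, all of whose vertices are black or white. Let $\overline\G^v$ and $\overline\G^f$ be the versions in which the distinguished vertex or face is not framed. In each case there is a chain map $\pi$ to the unframed version, which adds up the coefficients of the $0$-cells at $u^0$.

Composition with the Mukai graph gives an odd $u$ linear map $M:\G^v\to\G^f$ with $[\delta,M]=0$. Here a $0$-cell of the vertex is read as a start at a half-edge, and a $1$-cell as a unit start. The leaf of the new face is read as a side if its vertex is trivalent, and as a corner otherwise. So $M$ opens the vertex into a face with one or two sides. We have $\pi M=\overline M\pi$, where $\overline M$ makes the vertex black and sums over the ways of inserting a small loop in a corner.

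Let $U$ turn a univalent $\eta$-vertex, framed by its $0$-cell at $u^0$, into a unit vertex, and let it be zero in all other cases. The operator $d_\eta$ is the sum of $M-U$ over the $\eta$-vertices.

\begin{proposition}\label{prop K}
On each of $\G^v$ and $\G^f$ there are an operator $K$, and a chain map $\sigma$ from the unframed complex, such that
$$
[\delta,K]=1-\sigma\pi,\qquad\pi K=0,\qquad\pi\sigma=1 .
$$
We have $(Kw)(\Gamma)=\sum_FK_F\,w(\Gamma/F)$, where $K_F$ acts on the distinguished framing and raises its degree by $|F|+1$. The coefficient of $u^{-j}$ in an entry of $K_F$ is at most $C^{|F|+1}/j!$. Further, $K_F=0$ unless $F$ lies on the distinguished face, or is a tree through the distinguished vertex. The same bound and support condition hold for $\sigma$.
\end{proposition}

\begin{proof}
Consider first a face. Let $\mu(\Gamma)$ be the average of its sides. For an ordering $e_1,\ldots,e_n$ of an admissible set $F$, put $\mu_i=\mu(\Gamma/\{e_1,\ldots,e_i\})$. Define
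$$
K_F=\epsilon_n\sum_{\text{orderings}}\pm\,\kappa(\mu_0,\ldots,\mu_n),\qquad \epsilon_0=1,\quad\epsilon_n=(-1)^{n-1}\epsilon_{n-1},
$$
where $\pm$ is the sign of the ordering.

For the moment, use $T(X)$ in place of $C_-(X)$, and apply \eqref{eq koszul}. The terms omitting $\mu_i$, for $0<i<n$, cancel when $e_i$ and $e_{i+1}$ are exchanged. Since $\kappa$ commutes with subdivision, the terms omitting $\mu_0$ and $\mu_n$ cancel against the commutator of the edge contractions with the terms of $K$ having $n-1$ edges. Only $n=0$ remains, so $[\delta,K]=1$.

The operator $K$ does not raise the power of $u$, and it lowers that power whenever it starts from a $1$-cell or ends at a $0$-cell. On non-positive powers of $u$, the differentials of $T(X)$ and $C_-(X)$ differ by $w\mapsto u[X]\,\pi w$. So the three identities hold with $\sigma w=K(u[X]w)$.

As $\kappa$ is alternating, we may replace $\mu_i$ by $\mu_i-\mu_{i-1}$ for $i\ge1$. Let $s_e$ be the number of sides of $e$ on the face. Then
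$$
\|\mu_i-\mu_{i-1}\|\le\frac{2s_{e_i}}{s_{e_i}+\cdots+s_{e_n}},
$$
and $K_F=0$ if some $s_e$ is zero. The sum over all orderings of $\prod_is_{e_i}/(s_{e_i}+\cdots+s_{e_n})$ is $1$, by induction on $n$. Lemma \ref{lem circle} now gives the bound $2^n6^{n+1}/j!$.

For a vertex we use the transposed operators for the dual circle, and $\mu$ is the average of the corners. An ordering contributes only if each contraction changes the circle. So $F$ is a tree, contracted outwards from the distinguished vertex. An edge $e$ then adds $s_e$ corners, where $s_e+2$ is the valence of its far end. The same estimate applies, with the order reversed.
\end{proof}

\subsection{Pattern operators}

A \emph{pattern} in $\Gamma$ is a connected subgraph $\gamma$, together with its \emph{legs}, which are the other half-edges at its vertices. Let $\Gamma/\gamma$ be obtained by replacing $\gamma$ with one white vertex for each boundary cycle which has legs. Boundary cycles without legs are faces of $\Gamma$, and they disappear. A \emph{pattern operator} has the form
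$$
(Pw)(\Gamma)=\sum_\gamma P(\gamma)\otimes w(\Gamma/\gamma).
$$
Here $P(\gamma)$ depends only on the pattern, and frames the faces and $\eta$-vertices which disappear. Such an operator acts at white vertices, so it commutes with $d_\eta$ at the $\eta$-vertices already present.

Suppose that exactly one face or $\eta$-vertex disappears, and call it the \emph{centre}. For an operator to $\G^v$ or $\G^f$, the centre is the distinguished vertex or face. Let $|\gamma|$ be the number of edges of $\gamma$ plus the total valence, legs included, of its non-white vertices.

\begin{definition}
The operator $P$ is \emph{good} if the following hold whenever $P(\gamma)\ne0$.
\begin{enumerate}
\item Each edge of $\gamma$ lies on the central face or has a non-white end.
\item Each non-white vertex of $\gamma$ is joined in $\gamma$, through non-white vertices, to the central vertex or to a non-white vertex of the central face.
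\item The coefficient of each cell at $u^{-j}$ in $P(\gamma)$ is at most $C^{|\gamma|}/j!$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem good}
If $P$ is good, then so are $uP$, $MP$ and $KP$.
\end{lemma}

\begin{proof}
The first two cases are immediate. For the third, (1) and (2) follow from the support condition in Proposition \ref{prop K}. A coefficient of $KP$ is a sum over at most $2^{|\gamma|}$ sets $F$, over at most $4|\gamma|$ intermediate cells, and over the decompositions $j=j'+j''$, where $u^{-j'}$ comes from $K_F$. Each term is at most $C^{|\gamma|}/(j'!\,j''!)$, and $\sum1/(j'!\,j''!)=2^j/j!$. All the operators to which we apply the lemma are homogeneous, with $j\le|\gamma|$, by \eqref{eq degree} below. We include this inequality in the meaning of (3), so the factor $2^j$ is absorbed.
\end{proof}

\section{The master equation}

\subsection{Two elementary operators}

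Define $x:\G\to\G^v$ as follows. Its patterns have a single edge, which either joins the distinguished vertex $v$ to a white vertex, or is a loop at $v$. The vertex $v$ is framed by the average of the half-edges of this edge which lie at $v$.

\begin{lemma}\label{lem x}
We have $[D,x]=0$ and $\pi[\alpha,x]=0$.
\end{lemma}

\begin{proof}
In $[D,x]$, the terms whose two edges play the same roles in both orders cancel. In the other terms the two edges meet at a black vertex $c$. One joins $c$ to $v$. The other joins $c$ to a white vertex, or is a loop at $c$, or also joins $c$ to $v$. Each of these patterns arises in two ways, with opposite signs. In both ways $v$ is framed by the average of the edges from $v$ to $c$. So these terms cancel too.

Let $\theta:\G\to\overline\G^v$ turn a white vertex into the distinguished vertex. Then $\pi x=\pm[\alpha,\theta]$, and the second claim follows from $\alpha^2=0$.
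\end{proof}

\begin{lemma}\label{lem y}
There is a pattern operator $y:\G\to\G^f$, which preserves $\chi$ and involves no negative powers of $u$, such that $[D,y]=Mx$ and $\pi[\alpha,y]=0$. The operators $[\alpha,x]$ and $[\alpha,y]$ are good.
\end{lemma}

\begin{proof}
Let $\nu:\G\to\overline\G^f$ be the sum of the patterns with one edge, and with black or white vertices, in which just the distinguished face disappears. Contracting two edges in both orders shows that $[\delta,\nu]=0$. We have $\nu=\pm\overline M\theta+\nu_0$. The patterns in $\nu_0$ are a loop at a white vertex, and an edge with two univalent white ends. Separating the terms according to $\chi$ gives
$$
[D,\nu_0]=\pm\pi Mx,\qquad[\alpha,\nu_0]=0 .
$$
So we need a suitable lift of $\pm\nu_0$.

By a \emph{skeleton} we mean a connected ribbon graph with black and white vertices, and with one distinguished face, which is framed by a cell. Regard the cell as a leaf, and attach legs in all ways at the corners of the other faces, with at least one in each face. This defines a pattern operator, from which the skeleton can be recovered. Since this is the composition rule for black and white graphs, the commutator with $D$ can be computed on skeleta. It takes the boundary of the framing, expands a vertex, or makes a white vertex black while inserting a loop. A skeleton with a single face and no white vertex gives zero.

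Frame $\pm\nu_0$ by the average of the sides, and call the result $y_0$. Then $q=Mx-[D,y_0]$ is a cycle with $\pi q=0$. Its skeleta are planar, and their faces and white vertices number three in all. They have two edges and are framed by a side, or have three edges and are framed by a corner.

As $\pi q=0$, the side framings on each skeleton have total weight zero. We remove them by adding to $y_0$ some two-edge skeleta framed by corners. What remains of $q$ is still a cycle, so it is a combination of three-edge skeleta framed by $[X]$. There are three of these: the theta graph, the dumbbell with its outer face distinguished, and the dumbbell with the inside of a loop distinguished. The first two vanish, since they have automorphisms reversing the orientation. The third is the boundary of a figure eight framed by $[X]$. Adding a multiple of this gives $y$.

It remains to check goodness. The coefficients of $[\alpha,x]$ and $[\alpha,y]$ are bounded. The patterns of $x$ and $y$ satisfy (1) and (2), and composition with $\alpha$ adds one edge $e$ and no non-white vertex. So the only possible failure is that $e$ has two white ends and is not on the central face. A white vertex of $x$ or $y$ has at most one corner outside the central face, and $e$ is attached there. The two compositions give this pattern the coefficients obtained by contracting $e$ and by deleting $e$. These agree, since the coefficients of $x$ and $y$ do not depend on the number of legs in that corner. So the pattern does not occur in the commutator.
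\end{proof}

\subsection{The homotopy}

Let $\mathcal N\subset\G$ be spanned by the following chains, which express the rule for erasing a unit.
\begin{enumerate}
\item A graph with a unit vertex attached to a black vertex of valence greater than three, where no face is framed by a side of the attaching edge.
\item The difference, taken with the sign of the erasing rule, between a framed graph and the graph obtained from it by attaching a unit to a new trivalent vertex near the end of an edge. The framings are carried over by subdivision.
\end{enumerate}
Pattern operators preserve $\mathcal N$.

\begin{proposition}\label{prop a}
There is a good operator $a=\sum_{i\ge1}a_i:\G\to\G$, where $a_i$ raises $\chi$ by $i$, such that $[\delta+d_\eta,a]-\alpha$ takes values in $\mathcal N$.
\end{proposition}

\begin{proof}
Put
$$
x'=x-K[\alpha,x],\qquad r=Mx'-[\delta,y]=-MK[\alpha,x]-[\alpha,y],\qquad y'=y+Kr .
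$$
By Lemma \ref{lem x}, $[\alpha,x]=[\delta,x]$ is a cycle killed by $\pi$. So $[\delta,x']=0$. Then $r$ is a cycle, and $\pi r=0$ by Lemma \ref{lem y} and $\pi K=0$. So $[\delta,y']=Mx'$.

Let $a$ be $u(x'-y')$, followed by forgetting which vertex or face is distinguished. As $ux=uy=0$, only the terms containing $K$ survive. Hence $a$ raises $\chi$, and it is good by Lemma \ref{lem good}. In $x$, $y$, $x'$ and $y'$, the degree of the framing is one less than the number of edges of the pattern. So in $a$ we have
\begin{equation}\label{eq degree}
\text{degree of the framing}=\#\{\text{edges}\}-3 .
\end{equation}
On $\G^v$ the operators $K$ and $U$ commute with $\alpha$. Therefore
$$
[\delta+d_\eta,a]=-uMx'+(M-U)ux'=\pm[\alpha,UuKx].
$$

We compute $UuKx$. To pass from a $0$-cell at $u^0$ to a $0$-cell at $u^{-1}$, the operator $K$ must use exactly one edge. The resulting vertex must be univalent. So $UuK$ makes the distinguished vertex $v$ black, and attaches a unit in one of its corners. Modulo $\mathcal N$, only a bivalent $v$ contributes.

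Let $c,c'$ be the corners of such a vertex. The term with the unit in $c$ comes from the transpose of $\frac12\kappa(c,c')$. On the dual circle,
$$
\tfrac12\kappa(c,c')[X]=\tfrac14u^{-1}\bigl(\text{arc}(c,c')-\text{arc}(c',c)\bigr),
$$
so this term has coefficient $\pm\frac14$. Exchanging $c$ and $c'$ changes this sign, and also the sign in the erasing rule. Thus $UuK$ erases a bivalent vertex, with coefficient $\pm\frac12$.

The patterns of $x$ with $v$ bivalent correspond to the half-edges at white vertices. So $UuKx\equiv\pm\frac12N$ modulo $\mathcal N$, where $N$ multiplies a graph by the number of these half-edges. Since $[N,\alpha]=2\alpha$, the result follows, after changing the sign of $a$ if necessary.
\end{proof}

\subsection{The solution}

Regard $\chi$ as an operator on $\G$. Let $G=\sum G_k$ be the solution of $[\chi,G]=Ga$ with $G_0=1$, so that
\begin{equation}\label{eq G}
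G_k=\sum_{i_1+\cdots+i_m=k}\frac{a_{i_m}\cdots a_{i_1}}{i_m(i_m+i_{m-1})\cdots(i_m+\cdots+i_1)} .
\end{equation}
Put $Z=G(1)$.

\begin{proposition}\label{prop Z}
We have $(D+d_\eta)Z\in\mathcal N$, and $Z$ is the exponential of its connected part. A connected graph $\Gamma$ which occurs in $Z$ has at most $6\chi(\Gamma)$ edges, and its framing has degree at most $3\chi(\Gamma)$. The coefficient of a framing by cells with powers $u^{-j_1},u^{-j_2},\ldots$ is at most $C^{\chi(\Gamma)}/\prod j_i!$.
\end{proposition}

\begin{proof}
Let $W=(D+d_\eta)G-G(\delta+d_\eta)$. Since $[\chi,\alpha]=\alpha$,
$$
[\chi,W]=Wa+G\bigl([\delta+d_\eta,a]-\alpha\bigr).
$$
The part of $W$ which preserves $\chi$ is zero. By induction on $\chi$, $W$ takes values in $\mathcal N$. Applying it to $1$ gives the first claim.

By \eqref{eq G}, $Z(\Gamma)$ is a sum over \emph{histories}
$$
\Gamma=\Gamma_m,\qquad\Gamma_{r-1}=\Gamma_r/\gamma_r,\qquad\Gamma_0=\emptyset ,
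$$
where $m$ is the number of faces and $\eta$-vertices. The weight of a history is the integral of $\prod t_r^{i_r-1}$ over $1>t_1>\cdots>t_m>0$. The histories of a disjoint union are the shuffles of histories of the components. So $Z$ is multiplicative, which is the second claim.

Let $\Gamma$ be connected of genus $g$, with $E$ edges, $f$ faces, $n$ white vertices and $q$ $\eta$-vertices. Then $m=f+q\le\chi$. As black vertices are at least trivalent, Euler's formula gives
$$
E\le6g-6+3f+2(n+q)\le3\chi+3m\le6\chi .
$$
By \eqref{eq degree} the framing has degree $E-3m\le3\chi$.

Now we count histories. A history orders the $m$ centres. Each non-white vertex lies in exactly one of the $\gamma_r$, and we mark those of its half-edges which belong to edges of that $\gamma_r$. The order and the marks determine the history. Indeed, by conditions (1) and (2), $\gamma_m$ consists of the edges of its central face, if there is one, and the edges reached from the centre along marked half-edges. We then pass to $\Gamma/\gamma_m$ and repeat. So there are at most $m!\,4^E$ histories.

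The factors in the denominator of \eqref{eq G} are distinct positive integers, so each history has weight at most $1/m!$. Also $\sum|\gamma_r|\le3E$, and subdivision does not increase the coefficients of a framing. Condition (3) now gives the bound.
\end{proof}

\section{Comparison with the string vertices}\label{sec comparison}

\subsection{Back to black and white graphs}

Let $\G^{\rm fr}$ be the version of $\G$ in which the white vertices are framed too. It carries the operator $D+d_\eta$. In the term for a loop at a black vertex, we apply $\pi$ at the two white vertices concerned. Applying the map $\sigma$ of Proposition \ref{prop K} at every white vertex gives $\sigma:\G\to\G^{\rm fr}$. It commutes with $D+d_\eta$, because $\pi\sigma=1$.

The bounds of Proposition \ref{prop Z} hold for $\sigma Z$ as well, with the powers of $u$ at the white vertices included. Indeed, a coefficient of $\sigma Z$ is a sum over at most $2^E$ forests, and $\sigma$ raises the number of edges and the degree of the framing by the same amount.

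\begin{lemma}\label{lem J}
There is a map $J$ from $\G^{\rm fr}$ to the black and white graphs with all faces capped, which takes $D+d_\eta$ to $\partial+\sum uB+\Delta+d_\eta$. It respects disjoint unions and the powers of $u$, and $J\sigma(\mathcal N)=0$. It takes a graph with $E$ edges, framed by cells, to a signed sum of at most $C^E$ graphs.
\end{lemma}

\begin{proof}
If a face is framed by a side, attach its leaf one third of the way along that side, in the direction of the face. Call such a leaf \emph{stationary}. The two sides of an edge have opposite directions, so two stationary leaves never meet.

A corner of a face is a path from one such position to the next. If the face is framed by the corner, we sum over attaching the leaf at the vertices met by this path. These are the vertex at the corner, and the foot of the stationary leaf on the other side of the preceding edge, if there is one.

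A vertex framed by a half-edge gets its start there. A vertex framed by a corner gets a unit start in that corner, summed over the two positions if the corner contains a leaf. Unit vertices are composed with the disc.

We check the terms of the differential. The expansions which move a leaf off a vertex and onto an edge telescope along the path, leaving its two ends. The expansions which move a unit start onto a half-edge telescope in the same way. Together these give the boundary of the framing. All the other expansions expand the underlying graph. They distribute a leaf over the parts of a subdivided corner, and kill a unit start in a collapsed corner, as required. The operator $B$ sums over all corners, including those made by other leaves, and this is the image of $[X]$.

In $\Delta$, the unit inserted by $B$ forces one vertex of the Mukai graph to be erased. So $\Delta$ joins the two white vertices into one black vertex with a loop, summed over a corner of each. This is the term of $D$ for a loop at a black vertex. In $d_\eta$, a leaf lying at an $\eta$-vertex may land on the foot of the new leaf, and this is one of the crossings in the definition of $J$.

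For the signs, recall that metric graphs with $f$ faces form the product of $\mathbb R_{>0}^f$ with a complex moduli space. So an orientation in our sense orients the dual cell. Expansion puts the new edge first. Sewing respects complex orientations, so it does the same up to one overall sign. We absorb this sign in a factor $(\pm1)^{g-1}$ on each component.

Finally $J\sigma$ kills $\mathcal N$, by the rule for erasing a unit.
\end{proof}

Let $\beta$ be the connected part of $J\sigma Z$, with the weights $\hbar^g\lambda^{2g-2+n}$. By Proposition \ref{prop Z} and Lemma \ref{lem J}, it is a Maurer-Cartan element of $\g^c$. In the notation used above, a graph in $\beta_{g,n}$ has degree
$$
\bigl(6g-6+3f+2(n+q)-E\bigr)+(E-3f-3q)+q=6g-6+2n .
$$
So $\iota\beta$ has the degrees required of $\widehat V$.

\begin{lemma}\label{lem leading}
The chain $\beta_{0,3}$ is a combination of graphs without $\eta$-vertices, with total weight $\pm1/6$.
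\end{lemma}

\begin{proof}
We have $a(1)=\pm uK\alpha y(1)$, and $y(1)$ is an edge with two white ends. The only graph of the required type and degree is the tripod with white ends. Let $\mu_i$ be the average of the two sides of its edge $e_i$. On the path obtained by contracting $e_3$, the chain $\alpha y(1)$ has the value $\pm(\mu_1-\mu_2)$. So this contraction contributes
$$
\pm u\,\kappa\Bigl(\frac{\mu_1+\mu_2+\mu_3}3,\frac{\mu_1+\mu_2}2\Bigr)(\mu_1-\mu_2)=\pm\frac u6\,\kappa(\mu_3,\mu_1+\mu_2)(\mu_1-\mu_2).
$$
The terms $\kappa(\mu_3,\mu_1)\mu_1$ and $\kappa(\mu_3,\mu_2)\mu_2$ have the same total weight, and cancel. For distinct $w,w',v$, the total weight of $u\kappa(w,w')v$ is $\pm\frac12$, according to their cyclic order. So the contribution is $\pm1/6$. The three edges contribute equally, and the tripod has three automorphisms.
\end{proof}

Changing $\lambda$ to $-\lambda$ if necessary, we may take the sign to be positive.

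\subsection{Proof of Theorem \ref{thm vertices}}

First, the inclusion $\widehat\g\to\widehat\g^c$ is a quasi-isomorphism on each power of $\lambda$. Filter by $g$, by $k$, and by the number $m$ of capped faces and $\eta$-vertices. The graded differential consists of $\partial+\sum uB$ and the Mukai part of $d_\eta$. The homology of the first of these is the space of coinvariants of
$$
H_*(\mathcal M_{g,k+l+m})\otimes I^{\otimes m},\qquad I=(\C\eta\to\C\omega),
$$
under $S_k\times S_l\times S_m$, with the sign representation of $S_k$. The Mukai graph is an annulus, so it acts as the identity on $H_*(\mathcal M_{g,k+l+m})$. It therefore induces the differential of $I^{\otimes m}$, which is acyclic for $m>0$.

It follows from \cite[\S8.1]{C2} that $\iota\beta$ is gauge equivalent to a Maurer-Cartan element of $\widehat\g$ with the same degrees. The total weight of a chain of degree zero vanishes on boundaries, including those made by $d_\eta$. By Lemma \ref{lem leading}, $\iota\beta_{0,3}$ has total weight $1/2$. So $\iota\beta$ is gauge equivalent to $\widehat V$, by the uniqueness of $\widehat V$.

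It remains to count graphs. There are at most $C^E(2g)!$ connected ribbon graphs of genus $g$ with $E$ edges. To see this, contract a spanning tree, pass to the dual graph, and contract a spanning tree again. What is left has one vertex and $2g$ edges, so there are at most $(4g-1)!!\le4^{g}(2g)!$ possibilities for it. Each contraction is undone by choosing a plane tree with legs, of size at most $2E$, and there are at most $C^E$ of these.

In our case $E\le6\chi$ and the framing has degree at most $3\chi$. So there are at most $C^\chi$ choices of colours, cells and powers of $u$. The bound on the coefficients of $\sigma Z$, together with Lemma \ref{lem J}, finishes the proof. \qed

\section{Estimates on the Hochschild complex}

From now on $A$ is convergent. Let $\|\ \|_R$ be the $\ell^1$ norm in which a basis word of length $\ell$ has norm $R^\ell$.

\begin{lemma}\label{lem contraction}
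For large $R$ there are chain maps $i:H\to L$ and $p:L\to H$, inducing the identity on homology, and an operator $h$ with $1-ip=[b,h]$. All three are bounded for $\|\ \|_R$, and $h$ raises length by at most a constant.
\end{lemma}

\begin{proof}
Consider the edge with two white ends and a leaf in the middle. For a functional $\phi$ on $L$, let $\phi\cap$ be the operator obtained by applying $\phi$ at one output of this graph. Then $\tr\cap$ is the identity.

By non-degeneracy, there is a cycle $\omega_0\in L$ such that $\ip{\omega_0,-}-\tr$ is a coboundary. Truncate a primitive to the words of length zero, and call the result $\eta_0$. Then
$$
\ip{\omega_0,-}=\tr+\eta_0\circ b+\phi ,
$$
where the cocycle $\phi$ vanishes in length zero, and is at most $C^{\ell+1}$ on basis words of length $\ell$.

The operators $z\mapsto\ip{\omega_0,-}\cap z$ and $z\mapsto\pm\ip{z,-}\cap\omega_0$ are both given by a loop with a stem ending at a white vertex. They are homotopic. To get from one to the other, slide the leaf of $z$ onto the loop, pull the white vertex through the loop, and slide the leaf of $\omega_0$ onto the stem. So
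$$
1+\phi\cap=e_0+[b,h_0],
$$
where $e_0$ is the second operator, and $h_0$ is made from $\eta_0\cap$ and this homotopy. The image of $e_0$ has bounded length.

In each of the finitely many graphs involved, the output has at most one corner in the face of $z$. So the letters of $z$ which reach the output form a single block. The number of terms in which $n$ other letters are absorbed is bounded by a polynomial in $n$. For $R$ large, their contributions to the norm decrease like $(C/R)^n$. Hence $e_0$ and $h_0$ are bounded, and they raise length by at most a constant. The operator $\phi\cap$ lowers length, and has norm $O(1/R)$.

Multiplying by $(1+\phi\cap)^{-1}$ gives $1=e_1+[b,h_1]$, where $e_1$ and $h_1$ have the same properties as $e_0$ and $h_0$. Take any contraction $(i,p',h')$ of $L$ onto $H$, and put $p=p'e_1$ and $h=h_1+h'e_1$. These are bounded, as the image of $e_1$ is finite dimensional.
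\end{proof}

In the $\Z$ graded case we make all these choices homogeneous.

\begin{lemma}\label{lem gevrey}
Gevrey splittings exist, and in the $\Z$ graded case every graded splitting is Gevrey. Let $i_s:H[[u]]\to L_+$ be a Gevrey map inducing a splitting. Then there are a Gevrey chain map $p_s$ and a Gevrey operator $h_s$ with
$$
p_si_s=1,\qquad1-i_sp_s=[Q,h_s],\qquad p_sh_s=0 .
$$
Also, \eqref{eq cap} has a solution with $\omega$ and $\eta$ Gevrey.
\end{lemma}

\begin{proof}
On words of length $\ell$ we have $\|B\|_R\le R(\ell+1)$. So on these words
$$
\|(hB)^j\|_R\le C^j(\ell+Cj)^j\le C^{\ell+j}j! .
$$
The homological perturbation lemma \cite{Cr} therefore gives Gevrey maps
$$
i_\infty=\sum(-uhB)^ji,\qquad p_\infty=\sum p(-uBh)^j,\qquad h_\infty=\sum(-uhB)^jh .
$$
These form a homotopy equivalence between $L_+$ and $H[[u]]$. The induced differential on $H[[u]]$ is zero, by degeneration.

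Composites of Gevrey maps are Gevrey. So are the inverse and the square root of a Gevrey matrix which is $1$ modulo $u$. The Mukai pairing of basis words of lengths $\ell,\ell'$ is at most $C^{\ell+\ell'+1}$. Hence the Gram matrix of $i_\infty$, relative to the pairing on $H$, is Gevrey. Composing $i_\infty$ with its inverse square root gives a Gevrey splitting. A graded splitting differs from $i_\infty$ by a matrix which is polynomial in $u$, since $H$ is finite dimensional.

Put
$$
p_s=(p_\infty i_s)^{-1}p_\infty,\qquad h_s=(1-i_sp_s)h_\infty(1-i_sp_s).
$$
These satisfy the three identities. Finally, identify functionals on $L_-$ with series in $u$ of functionals on $L$. By non-degeneracy there is a Gevrey cycle $\omega$ in the image of $i_s$ such that $\ip{\omega,-}-\tr$ vanishes on that image. We take $\eta=(\ip{\omega,-}-\tr)\circ h_s$.
\end{proof}

With this $\omega$ and $\eta$, put $\beta^A=\rho(\beta)$. By Theorem \ref{thm vertices} this element can be used to compute the potential.

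\begin{proposition}\label{prop beta}
We can write $\beta^A_{g,n}=\sum c\,(z_1u^{-j_1})\cdots(z_nu^{-j_n})$, where the $z_i$ are basis words. In each term the total length and $\sum j_i$ are at most $C\chi$, and
$$
\sum|c|\prod_ij_i!\le C^\chi(2g)! .
$$
\end{proposition}

\begin{proof}
Take a graph occurring in Theorem \ref{thm vertices}. A face carrying $u^{-j}$ receives the coefficient $\omega_j$, which has length at most $C(j+1)$ and norm at most $C^{j+1}j!$. So there are at most $C\chi$ letters in all, and at most $C^\chi$ ways to distribute them. Each way gives a contraction of structure constants with at most $C\chi$ indices, and this has norm at most $C^\chi$. An $\eta$-vertex carrying $u^{-j}$, at which a word of length $\ell$ is read, costs $C^{\ell+j+1}j!$. The factorials are absorbed by those in Theorem \ref{thm vertices}.
\end{proof}

\section{The polarisation, and the proof of Theorem \ref{thm main}}

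We make the dependence on the splitting explicit, in the manner of \cite{CT}. Identify $L_-$ with $u^{-1}L[u^{-1}]\subset L((u))$, and let $\Omega$ be the residue pairing. For $z\in L_-$ write $Qz=Q_-z+z^+$, with $z^+\in L_+$. Then $\Delta$ is given by the form $\Omega(z^+,z')$. Define $\Phi:L_-\to L_+$ by
$$
\Phi z=h_sz^++i_s(p_sz)_+ ,
$$
where $(\ )_+$ takes the non-negative powers of $u$. From Lemma \ref{lem gevrey} and $p_sQ=0$ we find
$$
Q\Phi z-\Phi Q_-z=z^+,\qquad p_s(z-\Phi z)\in u^{-1}H[u^{-1}] .
$$
So $z\mapsto z-\Phi z$ is a chain map $L_-\to L((u))$. Its image in homology is the Lagrangian $\mathcal H_-$ defined by the splitting.

Let $\Theta$ be the symmetric part of the form $\Omega(\Phi z,z')$, and let $\partial_\Theta$ be the associated second order operator. The coboundary of $\Theta$ is $\Delta$. So $\exp(\hbar\partial_\Theta)$ takes the differential $Q+\hbar\Delta$ on $\Sym L_-$ to $Q$.

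The antisymmetric part of $\Omega(\Phi z,z')$ is a multiple of $\Omega(z-\Phi z,z'-\Phi z')$, which vanishes on homology. So on homology $\exp(\hbar\partial_\Theta)$ takes the action of $\mathcal H_-$ to multiplication. It also fixes $1$. It is therefore the identification of Fock spaces given by the polarisation. Thus the potential is
$$
\exp(\hbar\partial_\Theta)\exp(\beta^A/\hbar),
$$
evaluated on the functional $\phi_t=\Omega(t,p_s(-))$.

Now return to the indexing of $L_-$ in section \ref{sec potential}. Since $i_s$, $p_s$ and $h_s$ are Gevrey, basis words $z,z'$ of lengths $\ell,\ell'$ satisfy
$$
|\Theta(zu^{-j},z'u^{-j'})|\le C^{\ell+\ell'+j+j'+1}j!\,j'!,\qquad|\phi_t(zu^{-j})|\le C^{\ell+j+1}j!\,\|t\| .
$$

By Wick's formula, $F_{g,n}(t)$ is a sum over connected stable graphs $\Gamma$ of genus $g$ with $n$ legs. A vertex of genus $g_v$ and valence $n_v$ carries $n_v!\,\beta^A_{g_v,n_v}$, an edge carries $\Theta$, and a leg carries $\phi_t$. The numbers $2g_v-2+n_v$ add up to $\chi=2g-2+n$, and $\sum n_v\le3\chi$. By Proposition \ref{prop beta}, the graph $\Gamma$ contributes at most
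$$
C^\chi\,\|t\|^n\,\frac{\prod_v(n_v-1)!}{|\Aut\Gamma|}\,\prod_v(2g_v)! .
$$

Consider the graphs with first Betti number $r$. The sum of the middle factor over these is at most the number of such graphs equipped with a ribbon structure. One of those is specified by a plane spanning tree with legs, by the genera $g_v$, and by a choice and pairing of $2r$ of the legs. So there are at most $C^\chi r!$ of them. As $r+\sum g_v=g$, we have $r!\prod(2g_v)!\le(2g)!$. Summing over $r\le g$ gives
$$
|F_{g,n}(t)|\le C^{2g-2+n}(2g)!\,\|t\|^n .
$$

This proves the statements about convergence. By the polarisation identity,
$$
|\ip{t^{(1)},\ldots,t^{(n)}}_g|\le n^n\,C^{2g-2+n}(2g)!\prod_i\|t^{(i)}\| .
$$
Taking $t^{(i)}=\gamma_iu^{k_i}$, and using $n^n\le e^nn!$, gives the first inequality of Theorem \ref{thm main}. \qed

\section{The B model}\label{sec B}

Let $X$ be a smooth projective Calabi-Yau variety of dimension $d$ over $\C$, with a holomorphic volume form. Its B model potential was proposed in \cite[\S13]{C2}. It is the potential of a unital cyclic model of the derived category, for a graded splitting such as the one given by the complex conjugate of the Hodge filtration. Amorim and Tu \cite{AT} showed that it does not depend on the model.

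\begin{ntheorem}\label{thm B}
For every such $X$ and every graded splitting, the B model potential satisfies the conclusions of Theorem \ref{thm main}.
\end{ntheorem}

\begin{proof}
Let $\mathcal O(1)$ be very ample. The bundle $\mathcal E=\bigoplus_{i=0}^d\mathcal O(i)$ split generates the derived category \cite{Or}. Choose hermitian metrics, and let $A$ be the space of harmonic forms in $\Omega^{0,*}(X,\operatorname{End}\mathcal E)$. Transfer the product to $A$ using the homotopy $\bar\partial^*\mathsf G$, where $\mathsf G$ is the Green operator. The resulting $A_\infty$ structure is cyclic for the Serre pairing \cite{Po}. It is unital because the identity is harmonic, and it is smooth because $X$ is.

It is known that $A$ is convergent \cite{To}, and we recall the reason. The product $m_k$ is a sum over fewer than $4^k$ planar binary trees. Multiplication, harmonic projection and $\bar\partial^*\mathsf G$ are all bounded on the Sobolev space with $d+1$ square integrable derivatives. So each tree contributes at most $C^k$.

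The splitting is Gevrey by Lemma \ref{lem gevrey}, so Theorem \ref{thm main} applies.
\end{proof}

For a threefold, the free energy in genus $g\ge2$ is defined by the dilaton equation. It is $\ip{\tau_1(\gamma)}_g/(2g-2)$, where $\gamma$ is the class of the volume form. By Theorem \ref{thm B} it is at most $C^g(2g)!$. So the perturbation series of the B model on every compact projective Calabi-Yau threefold has a Borel transform with a positive radius of convergence.

\end{document}
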